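\documentclass[12pt,a4paper]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[a4paper,left=25mm,right=25mm,top=30mm,bottom=30mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}

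\begin{document}

\title[Principal $2$-blocks with abelian hyperfocal subgroups]
{Splendid Rickard equivalences for principal $2$-blocks with abelian
hyperfocal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the principal $2$-block of a finite group $G$ with an abelian
hyperfocal subgroup $Q$ is splendidly Rickard equivalent to the principal
block of $N_G(Q)$. This settles Rouquier's Conjecture for principal
$2$-blocks. More generally, we obtain such an equivalence for every $2$-block
covering the principal block of a normal subgroup with abelian Sylow
$2$-subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Rouquier's Conjecture \cite[A.2]{Rou01} extends Brou\'e's Abelian Defect Group
Conjecture to certain non-abelian defect groups. It asserts that a block of a
finite group $G$ whose hyperfocal subgroup $Q$ is abelian is basically Rickard
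equivalent to its Brauer correspondent in $N_G(Q)$. For the principal
$p$-block, $Q$ is a Sylow $p$-subgroup of $O^p(G)$ (see \cite{Pui00}).
Principal $2$-blocks with abelian defect groups were dealt with by Craven and
Rouquier \cite{CR13}, building on the reduction of Marcus \cite{Mar96} and on
Okuyama's work on $\SL_2(q)$ \cite{Oku00}, among others. For non-abelian defect
groups much of the evidence concerns characters. Watanabe \cite{Wat14} counted
them when $Q$ is cyclic, and Horimoto and Watanabe \cite{HW12} constructed
perfect isometries for principal blocks in that case. Hu and Zhou \cite{HZ17}
counted them for $Q\cong C_{2^n}\times C_{2^n}$ under further hypotheses. For
recent work on the hyperfocal subalgebras of such blocks, see \cite{HZZ26}.

The purpose of this article is to prove the conjecture for all principal
$2$-blocks. We take our strategy from the work of Koshitani, Lassueur and
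Sambale on semidihedral defect groups \cite{KLS22}. A classification by Sylow
$2$-subgroups and the Alperin--Dade theorem leave a short list of groups. For
these, an equivalence is glued from its Brauer quotients, and Linckelmann's
theorem is used to recognize an equivalence from the images of the simple
modules. The new difficulty is the presence of automorphisms of even order,
namely field automorphisms of $\SL_2(2^n)$ and permutations of simple factors.
The reduction of \cite{Mar96} does not cover them, and invariance under them is
not enough, since the Brauer quotients at these automorphisms must again induce
derived equivalences. Our main step is to construct a complex for $\SL_2(2^n)$
whose Brauer quotient at a $2$-group of field automorphisms is the analogous
complex over the fixed field.

We need some notation for the statement. Let $k$ be an algebraically closed
field of characteristic~$2$. Let $S$ be a direct product of non-abelian simple
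groups with an abelian Sylow $2$-subgroup $Q$, and set
\[
H:=N_S(Q),\qquad \widetilde H:=N_{\Aut(S)}(Q),\qquad
\Gamma_S:=(S\times H)\,\Delta\widetilde H\le \Aut(S)\times\widetilde H .
\]
We call a bounded complex $C$ of $k\Gamma_S$-modules \emph{admissible} if:
\begin{itemize}
\item[\sf(A1)] its terms are relatively $\Delta\widetilde H$-projective
$2$-permutation modules;
\item[\sf(A2)] for every $2$-subgroup $U\le\widetilde H$, the Brauer quotient
$C(\Delta U)$ is a two-sided tilting complex between $B_0(kC_S(U))$ and
$B_0(kC_H(U))$;
\item[\sf(A3)] $\Delta C_{\widetilde H}(Q)$ acts trivially on $C(\Delta Q)$.
\end{itemize}

\begin{Theorem}\label{Main}
The following assertions hold.
\begin{enumerate}
\item[\rm(a)] Let $G$ be a finite group and let $N$ be a normal subgroup with an
abelian Sylow $2$-subgroup $Q$. Let $b$ be a block idempotent of $kG$ covering
the principal block of $kN$, and let $c:=\Br_Q(b)$ be its Harris--Kn\"orr
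correspondent in $kN_G(Q)$. Then $kGb$ and $kN_G(Q)c$ are splendidly Rickard
equivalent.
\item[\rm(b)] Every direct product of non-abelian finite simple groups with
abelian Sylow $2$-subgroups has an admissible complex.
\end{enumerate}
\end{Theorem}

There is no hypothesis on $G/N$ in (a), and the equivalences are induced from
the complexes in (b). Splendid Rickard equivalences are basic, and they lift to
any complete discrete valuation ring with residue field $k$ by
\cite[Theorem~5.2]{Ric96}. Taking $N=O^2(G)$ we therefore obtain:

\begin{Corollary}
Rouquier's Conjecture holds for the principal $2$-blocks of all finite groups.
\end{Corollary}

We make no claim about odd primes, or about $2$-blocks other than those in
Theorem~\ref{Main}(a).

\section{Notation}

Groups are finite, apart from the algebraic groups in Section~\ref{sec:SL2},
and modules are finitely generated left modules. We write $B_0(kG)$ for the
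principal block of $kG$ and $\Delta G:=\{(g,g)\mid g\in G\}$. A module for a
direct product of two groups is viewed as a bimodule, in either order, by means
of inversion. Characteristic $2$ allows us to ignore signs in complexes.

For a $2$-group $U$ acting on a module $M$, we write $M(U)$ for the Brauer
quotient and $\Br_U$ for the Brauer map. On $2$-permutation modules the Brauer
construction commutes naturally with $\otimes_k$. If $U$ acts on a group $S$,
then $\Br_U$ maps the principal block idempotent of $kS$ to that of $kC_S(U)$,
by Brauer's third main theorem for $S\rtimes U$.

Let $A$ and $A'$ be symmetric algebras, and let $X$ be a bounded complex of
$(A,A')$-bimodules which are projective on each side. It is a \emph{two-sided
tilting complex} if the adjunction maps $A\to X\otimes_{A'}X^*$ and
$A'\to X^*\otimes_AX$ are quasi-isomorphisms, and a \emph{Rickard complex} if
they are homotopy equivalences. For blocks with a common defect group $D$, it is
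\emph{splendid} if its terms are relatively $\Delta D$-projective
$2$-permutation modules. We shall use the following known results.

\begin{itemize}
\item[\sf(K1)] \emph{Gluing} (\cite[\S4]{Ric96}, \cite[\S5]{Rou01}). Let
$G'\le G$ contain a Sylow $2$-subgroup $P$ of $G$ and control its fusion. Let
$e$, $f$ be central idempotents of $kG$, $kG'$. Let $X$ be a bounded complex of
$(kGe,kG'f)$-bimodules whose terms are relatively $\Delta P$-projective
$2$-permutation modules. Then $X$ is a Rickard complex if and only if, for all
$U\le P$, the complex $X(\Delta U)$ is two-sided tilting between
$kC_G(U)\Br_U(e)$ and $kC_{G'}(U)\Br_U(f)$.

This is usually stated for principal blocks, but the idempotents play no role.
The Brauer construction at $\Delta U$ takes the adjunction maps of $X$ to those
of $X(\Delta U)$, and a bounded complex of $2$-permutation modules is
contractible if and only if all its Brauer quotients are acyclic \cite{Bou98}.

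\item[\sf(K2)] (\cite[Theorem~2.1]{Lin96}) Let $M$ induce a stable equivalence of
Morita type between indecomposable non-simple symmetric $k$-algebras. Then $M$
is the direct sum of an indecomposable bimodule $M'$ and a projective bimodule.
Tensoring with $M'$ sends simple modules to indecomposable non-projective
modules. If these are all simple, then $M'$ induces a Morita equivalence.

\item[\sf(K3)] (\cite[Theorem~5.1]{Ric02}, with \cite{Ric91}) Let $\Lambda$ be a
symmetric $k$-algebra and let $X_1,\dots,X_r$ generate $D^b(\Lambda)$. Assume
that $\Hom(X_i,X_j[m])=0$ for $m<0$ and that $\dim\Hom(X_i,X_j)=\delta_{ij}$.
Then there is a two-sided tilting complex between $\Lambda$ and a symmetric
algebra which sends the $X_i$ to the simple modules.

\item[\sf(K4)] (\cite{Alp76}, \cite{Dad77}) Let $G\trianglelefteq\widetilde G$ have
odd index, and assume that $\widetilde G=G\,C_{\widetilde G}(P)$ for a Sylow
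$2$-subgroup $P$. Then restriction is an isomorphism from the category of
$B_0(k\widetilde G)$-modules to that of $B_0(kG)$-modules.
\end{itemize}

\section{Finite groups with abelian Sylow 2-subgroups}

We start from Walter's classification. We have added to it the well-known
structure of the groups $H$ and $\widetilde H$.

\begin{Theorem}[\cite{Wal69}, \cite{Bom80}]\label{Walter}
Let $N$ have abelian Sylow $2$-subgroups and assume that $O_{2'}(N)=1$. Then
$O^{2'}(N)$ is the direct product of an abelian $2$-group and of simple groups
$S$ of the following types.
\begin{enumerate}
\item[\rm(1)] $S=\SL_2(2^n)$ with $n\ge2$. Here $H$ is a Borel subgroup and
$\widetilde H=H\rtimes\Phi$.
\item[\rm(2)] $S=\PSL_2(q)$ with $q>5$ and $q\equiv\pm3\pmod 8$. Here
$H\cong\mathfrak A_4$ and $\widetilde H=\mathfrak S_4\times\Phi$, where
$\mathfrak S_4=N_{\PGL_2(q)}(Q)$.
\item[\rm(3)] $S=J_1$, or $S={}^2G_2(3^{2m+1})$ with $m\ge1$. Here $|H|=168$ and
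$\widetilde H=H\times\Phi$.
\end{enumerate}
In each case $Q$ is a suitable Sylow $2$-subgroup of $S$, we have $C_S(Q)=Q$,
and $\Phi$ is the cyclic group of field automorphisms (trivial for $J_1$). In
types {\rm(2)} and {\rm(3)} the order of $\Phi$ is odd.
\end{Theorem}

In particular $kH$ is a block for any direct product $S$ of these simple groups.

\begin{Lemma}\label{fusion}
Let $S$ be a group with an abelian Sylow $2$-subgroup $Q$, and set $H:=N_S(Q)$.
\begin{enumerate}
\item[\rm(a)] If $S\trianglelefteq G$, then $N_G(Q)$ contains a Sylow
$2$-subgroup of $G$ and controls its fusion.
\item[\rm(b)] If a $2$-group $U$ acts on $S$ and stabilizes $Q$ and $sQs^{-1}$,
where $s\in S$, then $s\in C_S(U)H$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The subgroup $Q$ is abelian and strongly closed, hence normal in the fusion
system of $G$ by \cite[Corollary~I.4.7]{AKO11}. This is (a). For (b) we work in
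$S\rtimes U$, where $s^{-1}Us\le HU$. Multiplying $s$ on the right by an element
of $H$, we may assume that $s^{-1}Us\le QU$. The centralizer of $U$ is
$C_S(U)\times Z(U)$, so (a) gives $s\in C_S(U)HU\cap S=C_S(U)H$.
\end{proof}

\section{The principal $2$-blocks of $\SL_2(2^n)$ and its Borel subgroup}
\label{sec:SL2}

In this section we construct an admissible complex for $S:=\SL_2(q)$, where
$q=2^n$ and $n\ge2$. That the two blocks are derived equivalent is Okuyama's
theorem \cite{Oku00}. We give a different construction, whose Brauer quotients
can be read off. We first describe the intended images of the simple modules.
We then grade $kS$ compatibly with the field automorphisms, and use the grading
to truncate a bar resolution.

Indices are taken in $\ZZ/n$, and $I,I'$ always denote \emph{proper} subsets of
$\ZZ/n$. We write $1_I\in\ZZ^n$ for the characteristic vector of $I$,
$\one:=(1,\dots,1)$ and $I-1:=\{i-1\mid i\in I\}$. For $v\in\RR^n$ let $|v|$ be
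the sum of the coordinates. Inequalities between vectors, strict or not, hold in
every coordinate. Define
\[
(Lv)_i:=2v_i-v_{i-1},\qquad \Sigma:=\{v\in\RR^n\mid L^{-1}v\ge0\}.
\]
The entries of $L^{-1}$ are the numbers $2^r/(q-1)$ with $0\le r<n$, so the cone
$\Sigma$ contains $\NN^n$. Moreover
\begin{equation}\label{L}
L\one=\one,\qquad |Lv|=|v|,\qquad L1_{I-1}=2\cdot1_{I-1}-1_I,\qquad
0\le L^{-1}1_I<\one .
\end{equation}

Write $H=Q\rtimes T$, where $Q$ consists of the matrices
$u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $T$ is the
diagonal torus, and let
$w:=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Set
$\Lambda:=kH$ and $A:=B_0(kS)=kSe$. We identify $\Irr(T)$ with $\ZZ/(q-1)$ so
that $\mathrm{diag}(a,a^{-1})\mapsto a^2$ corresponds to $1$, and with
$\ZZ^n/L\ZZ^n$ through $v\mapsto\sum_i2^iv_i$. Each of these \emph{weights} is
represented by exactly one vector $1_I$. Let $e_\lambda\in kT$ be the idempotent
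of the weight $\lambda$.

Under conjugation, a weight $\lambda\ne0$ occurs once in $kQ$, on the element
$\sum_{x\ne0}x^{-\lambda}u(x)$. Let $t_i$ be this element for $\lambda=2^i$. The
weights of $J(kQ)/J(kQ)^2$ are the $2^i$, so
\[
kQ=k[t_0,\dots,t_{n-1}]/(t_0^2,\dots,t_{n-1}^2).
\]
The group $\Phi$ permutes the $t_i$ cyclically. We grade $\Lambda$ by $\ZZ^n$,
with $T$ in degree $0$ and $t_i$ in degree $1_{\{i\}}$, and we set
$t^K:=\prod_{i\in K}t_i$.

The algebra $kS$ is the product of $A$ and the simple Steinberg block. The
simple $A$-modules are the $V_I:=\bigotimes_{i\in I}V_i$, where $V_i$ is the
$i$-th Frobenius twist of the natural module. The tensor basis
$(v_K)_{K\subseteq I}$ of $V_I$ satisfies $wv_K=v_{I\setminus K}$, and $v_K$ has
weight $\lambda_I+1_K$, where $\lambda_I$ is the class of $-1_{I-1}$. These
weights are distinct. From
$u(x)v_\emptyset=\sum_K\bigl(\prod_{i\in K}x^{2^i}\bigr)v_K$ we see that
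$v_\emptyset$ generates $V_I$ over $kQ$ and is killed by $t_j$ for $j\notin I$.
Hence
\begin{equation}\label{simple}
V_I\cong kQ/(t_j\mid j\notin I),\qquad t^Kv_\emptyset\in k^\times v_K
\quad(K\subseteq I).
\end{equation}

Let $\mathcal M$ be the category of finitely generated
$k[y_0,\dots,y_{n-1}]$-modules graded by $\ZZ\times\Irr(T)$, where $y_i$ has
degree $1$ and weight $2^i$. For $E\in\mathcal M$ let $\mathsf K(E)$ be the
complex of $\Lambda$-modules with $kQ\otimes E_r^*$ in homological degree $r$
and differential $\sum_it_i\otimes y_i^*$. Here $T$ acts by $\lambda$ on the
dual of the $\lambda$-weight space. By Koszul duality
\cite[Theorem~2.12.6]{BGS96}, $\mathsf K$ induces an anti-equivalence from
$D^b(\mathcal M)$ to the bounded derived category of $\ZZ$-graded
$\Lambda$-modules, and
\begin{equation}\label{Koszul}
\Hom_{D^b(\Lambda)}(\mathsf K(E'),\mathsf K(E)[m])\cong
\bigoplus_{i+j=m}\Ext^i(E,E')_j ,
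\end{equation}
where the subscript refers to classes of weight $0$ which raise degrees by $j$.

Let $R_I:=k[y_j\mid j\notin I]\in\mathcal M$, with $1$ in degree $0$ and weight
$\lambda_I$. By \eqref{simple}, $\mathsf K(R_I)$ is the minimal projective
resolution of the $\Lambda$-module $V_I$. Define
\[
\mathfrak a_I:=\operatorname{span}\{y^a\in R_I\mid a-1_{I-1}\in\Sigma\},\qquad
X_I:=\mathsf K(\mathfrak a_I).
\]
Then $\mathfrak a_I$ is an ideal of $R_I$ which contains all monomials of degree
at least $q$.

We study these ideals on a toric crepant resolution of the quotient singularity
$\frac1{q-1}(1,2,\dots,2^{n-1})$ (compare \cite{DHZ06}), following the idea of
the derived McKay correspondence \cite{BKR01}. Let $(k^\times)^n$ act on the
affine space with coordinates $y_i,z_i$ $(i\in\ZZ/n)$ so that $y^az^\mu$ has
character $a-L\mu$. The semistable locus for the character $\one$ is given by
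\[
y\ne0\qquad\text{and}\qquad (y_i,z_{i-1})\neq(0,0)\ \text{ for all }i.
\]
For each $I$, the characters of the $y_j$ $(j\notin I)$ and the $z_{i-1}$
$(i\in I)$ form a basis of $\ZZ^n$. So the action on this locus is free, and the
quotient $Z$ is a smooth quasi-projective variety. Each $c\in\ZZ^n$ defines a
line bundle $\OO(c)$. Let $Z_I\subseteq Z$ be defined by $y_i=0$ for $i\in I$.
Its open subset $Z_I^\circ$, on which the other $y_j$ do not vanish, is an
affine space, and $Z$ is the disjoint union of the $Z_I^\circ$.

\begin{Lemma}\label{cohomology}
Let $K$ be a proper subset of $\ZZ/n$ with complement $J$, and let $c\in\ZZ^n$.
Assume one of the following:
\begin{enumerate}
\item[\rm(i)] $K=\emptyset$ and $c=1_I-1_{I'}$;
\item[\rm(ii)] $c=d+L\eta$, where $d,\eta\in\RR^n$, $d\ge0$ and $\eta_{j-1}=0$
for all $j\in J$.
\end{enumerate}
Then $H^r(Z_K,\OO(c))=0$ for $r>0$. A basis of $H^0(Z_K,\OO(c))$ is formed by
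the $y^az^\mu$ with $\mu\in\ZZ^n$, $a=c+L\mu\in\NN^J$, and $\mu_{j-1}\ge0$ for
all $j\in J$. In case {\rm(ii)} the last condition can be replaced by
$\mu+\eta\ge0$.
\end{Lemma}

\begin{proof}
Let $W:=(\mathbb A^2\setminus0)^J\times(\mathbb A^1\setminus 0)^K$, with
coordinates $(y_j,z_{j-1})$ for $j\in J$ and $z_{i-1}$ for $i\in K$. Let $W_0$
be its closed subset $y=0$. We must compute the part of character $c$ in
$H^*(W\setminus W_0,\OO)$. So we only consider Laurent monomials $y^az^\mu$ with
$a=c+L\mu\in\ZZ^J$.

Call such a monomial \emph{consistent} if, for every $j\in J$, the integers
$a_j$ and $\mu_{j-1}$ are both negative or both non-negative. By the K\"unneth
formula, $H^r(W,\OO)_c$ has as a basis the consistent monomials with exactly $r$
negative $a_j$. The local cohomology $H^*_{W_0}(W,\OO)_c$ lies in degree $|J|$
and has as a basis the monomials with $a_j<0$ for all $j\in J$. Its map to
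$H^{|J|}(W,\OO)_c$ sends each consistent monomial to itself. By the long exact
sequence of local cohomology, it suffices to show:
\begin{itemize}
\item[$(\alpha)$] if $a_j<0$ for all $j\in J$, then the monomial is consistent;
\item[$(\beta)$] in a consistent monomial, the $\mu_{j-1}$ with $j\in J$ are all
negative or all non-negative.
\end{itemize}

Assume (i). If $a\le-\one$, then $\mu\le-\one-L^{-1}1_I+L^{-1}1_{I'}<0$ by
\eqref{L}, which proves $(\alpha)$. If $\mu_i\ge0>\mu_{i-1}$, then
$a_i=c_i+2\mu_i-\mu_{i-1}\ge0$ and the monomial is not consistent. This proves
$(\beta)$.

Assume (ii) and set $\nu:=\mu+\eta$. Then $a=d+L\nu$, and $\nu_{j-1}=\mu_{j-1}$
for $j\in J$. In the situation of $(\alpha)$ we have $\nu=L^{-1}(a-d)<0$, as
required. Now take a consistent monomial and suppose that $\nu_i\ge0$. If
$i\in K$, then $\nu_{i-1}=2\nu_i+d_i\ge0$. If $i\in J$, then $\nu_{i-1}<0$ would
give $a_i>0$, so again $\nu_{i-1}\ge0$. Hence $\nu\ge0$ or $\nu<0$. This proves
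$(\beta)$ and the last assertion.
\end{proof}

\begin{Proposition}\label{simpleminded}
The objects $X_I$ of $D^b(\Lambda)$ satisfy the hypotheses of {\sf(K3)}.
\end{Proposition}

\begin{proof}
Let $\mathcal D$ be the bounded derived category of coherent sheaves on $Z$
which are equivariant for the action of $k^\times$ giving $y^az^\mu$ the degree
$|a|$.

First, any family consisting of one line bundle on each $Z_I$, together with all
degree shifts, generates $\mathcal D$ as a thick subcategory. Indeed, order the
strata $Z_I^\circ$ by decreasing $|I|$, so that the initial unions are closed,
and argue by induction. Modulo the objects supported on the earlier strata, the
objects supported on these strata and $Z_I^\circ$ are generated by sheaves on
$Z_I^\circ$. Since $Z_I^\circ$ is an affine space, they are generated by the
shifts of any one line bundle.

Set $\mathcal T:=\bigoplus_I\OO(-1_I)$. The Koszul resolution of $\OO_{Z_I}$ is
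made of the bundles $\OO(-1_K)$ with $K\subseteq I$, so the shifts of
$\mathcal T$ generate $\mathcal D$. By Lemma~\ref{cohomology}(i), $\mathcal T$
has no higher self-extensions. If $a=1_I-1_{I'}+L\mu\ge0$ with $\mu\in\ZZ^n$,
then $\mu>-\one$ by \eqref{L}, and so $\mu\ge0$. Therefore, putting all $z_i=1$
identifies $H^0(Z,\OO(1_I-1_{I'}))$ with the space of all polynomials in $y$ of
weight $1_I-1_{I'}$. Tilting theory now gives an equivalence
\[
\mathcal D\longrightarrow D^b(\mathcal M),\qquad
\mathcal F\longmapsto\bigoplus_{I'}R\Gamma(Z,\mathcal F(1_{I'})),
\]
where the summand indexed by $I'$ has weight $1_{I'}$.

Set $\mathcal F_I:=\OO_{Z_I}(1_{I-1})$. For $y^a\in R_I$ there are unique $I'$
and $\mu\in\ZZ^n$ with $a-1_{I-1}=1_{I'}+L\mu$. By \eqref{L}, we have $\mu\ge0$
if and only if $a-1_{I-1}\in\Sigma$. So Lemma~\ref{cohomology}(ii) with $\eta=0$
shows that $\mathcal F_I$ is mapped to $\mathfrak a_I$. The shifts of the
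$\mathcal F_I$ generate $\mathcal D$, hence the $X_I$ generate $D^b(\Lambda)$.

Finally, the Koszul resolution of $\mathcal F_I$ shows that
$R\mathcal Hom(\mathcal F_I,\mathcal F_{I'})$ is zero if $I\cup I'=\ZZ/n$, and
is otherwise
\[
\bigoplus_{I\setminus I'\subseteq K\subseteq I}
\OO_{Z_{I\cup I'}}(1_{I'-1}-1_{I-1}+1_K)[-|K|],
\]
with degrees lowered by $|K|$ in the summand indexed by $K$. By \eqref{L},
Lemma~\ref{cohomology}(ii) applies to this summand with
\[
\eta=\tfrac12(1_{I'-1}-1_{I-1}),\qquad d=1_K+\tfrac12(1_{I'}-1_I)\ge0 .
\]
Thus $\Ext^*(\mathfrak a_I,\mathfrak a_{I'})$ has a basis indexed by the sets
$K$ and the sections $y^az^\mu$. In \eqref{Koszul} such a basis element has
$m=|K|+(|a|-|K|)=|a|\ge0$. If $m=0$, then $0=|a|=|d|+|\mu+\eta|$, so that
$d=0=\mu+\eta$. This means that $I=I'$, $K=\emptyset$ and $\mu=0$, and the basis
element is the identity.
\end{proof}

Call a $\QQ^n$-grading of the algebra $kS$ \emph{compatible} if it extends the
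grading of $\Lambda$. The idea of transferring a grading along a stable
equivalence is due to Rouquier \cite{Rou11}. Here we need the transfer to be
$\Phi$-equivariant, although $\Phi$ may have even order. Let $M$ denote $A$
viewed as a $(\Lambda,A)$-bimodule. Since $Q$ is a trivial intersection
subgroup, $M$ induces a stable equivalence of Morita type. It has no projective
summand, because $\dim V_I<q$ for all $I$. So $M$ is indecomposable, and is the
Scott module $\Sc(H\times S,\Delta Q)$.

\begin{Lemma}\label{grading}
There is a compatible grading of $kS$ whose homogeneous components are permuted
by $\Phi$ according to its action on $\QQ^n$ by cyclic shifts.
\end{Lemma}

\begin{proof}
The grading of $\Lambda$ defines a torus
$\mathbb T\cong(k^\times)^n$ in $\Aut(\Lambda)$. Let $\mathcal G$ be the
algebraic group of automorphisms of $kS$ which stabilize $\Lambda$ and induce an
element of $\mathbb T$ on it. Let $\mathcal N$ be the kernel of
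$\mathcal G\to\mathbb T$.

\smallskip\noindent\textbf{Claim 1.} The map $\mathcal G\to\mathbb T$ is
surjective.

Let $\tau\in\mathbb T$. By \eqref{simple}, twisting by $\tau$ fixes each
$\Lambda$-module $V_I$ up to isomorphism. By {\sf(K2)}, the non-projective
summand of $M^*\otimes_\Lambda{}_\tau M$ therefore induces a Morita equivalence
fixing all simple $A$-modules. So it is ${}_\theta A$ for some
$\theta\in\Aut(A)$. The $(\Lambda,A)$-bimodules ${}_\tau M$ and ${}_\theta A$
are stably isomorphic and have no projective summands, so they are isomorphic.
An isomorphism is left multiplication by a unit of $A$. After changing $\theta$
by an inner automorphism, we thus have $\theta(xe)=\tau(x)e$ for $x\in\Lambda$.
The Steinberg module is projective over $\Lambda$, hence gradable, so there is a
similar automorphism of the Steinberg block. Together they extend $\tau$.

\smallskip\noindent\textbf{Claim 2.} Let $\widehat Q$ be the sum of the elements
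of $Q$. Then $\mathcal N$ consists of the conjugations by the elements $1+\zeta$
with $\zeta\in\widehat Q\,kT$.

For $\theta\in\mathcal N$ we have $M\otimes_A{}_\theta A\cong M$, whence
${}_\theta A\cong A$. With the Skolem--Noether theorem, this shows that $\theta$
is inner. So $\mathcal N$ is the image of the unit group of $(kS)^H$, and is
connected. The group $H$ has $q$ conjugacy classes and acts freely by
conjugation on $S\setminus H$, with $q$ orbits. Since $S$ has $q+1$ classes, we
get $\dim\mathcal N=2q-(q+1)=q-1$.

The ideal $\widehat Q\,kT$ of $\Lambda$ is central, has square zero and has
dimension $q-1$. Consider
\[
\Pi:=kS/(\Lambda+kS\cdot J(\Lambda))=k[HwH/Q].
\]
This is a free left $\Lambda$-module on the image $\overline w$ of $w$.
Conjugation by $1+\zeta$ acts on $\Pi$ as left multiplication by $1+\zeta$.
Hence $1+\widehat Q\,kT$ injects into $\mathcal N$, and Claim~2 follows by
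comparing dimensions.

\smallskip
In particular $\mathcal N$ is unipotent. So each maximal torus of $\mathcal G$
is isogenous to $\mathbb T$ and defines a compatible grading, and every
compatible grading arises in this way. By the conjugacy of maximal tori,
$\mathcal N$ acts transitively on the non-empty set of compatible gradings.

A compatible grading induces a grading of each space $e_\lambda\Pi e_{-\lambda}$.
This space has the basis $e_\lambda\overline w$, $\widehat Qe_\lambda\overline w$,
and $\widehat Q$ is homogeneous of degree $\one\neq0$. Hence there is a unique
$\zeta\in\widehat Q\,kT$ such that all $e_\lambda(1+\zeta)\overline w$ are
homogeneous. Conjugating the grading by $1+\zeta'$ replaces $\zeta$ by
$\zeta+\zeta'$. So exactly one compatible grading has $\zeta=0$. Now $\Phi$ acts
on the compatible gradings, by transport followed by a shift of coordinates. It
fixes $w$ and permutes the $e_\lambda$, so it fixes this grading.
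\end{proof}

In the next two statements the compatible grading is arbitrary. Let
\[
x_I:=e\,e_{\lambda_I}\,w\,t^I e_{\lambda_I}\in A,
\]
and let $x_{I,0}$ be its component of degree $0$. Let $\varepsilon_I$ be the
Fitting idempotent of $x_{I,0}$, that is, the idempotent in $x_{I,0}k[x_{I,0}]$
such that $(1-\varepsilon_I)x_{I,0}$ is nilpotent.

\begin{Lemma}\label{positive}
The idempotent $\varepsilon_I$ has degree $0$, and $A\varepsilon_I$ is a
projective cover of $V_I$. If $\varepsilon_{I'}J(A)\varepsilon_I$ has a non-zero
component of degree $d$, then
\[
d+1_{I'-1}-1_{I-1}\in\Sigma\qquad\text{and}\qquad
|d|+\tfrac12(|I'|-|I|)\ge\tfrac12 .
\]
\end{Lemma}

\begin{proof}
Suppose that $x_Iv_K\ne0$ in $V_{I'}$. By \eqref{simple} we have
$I\subseteq I'\setminus K$, and both $v_K$ and $v_{I'\setminus(K\cup I)}$ have
weight $\lambda_I$. This forces $K=\emptyset$ and $I'=I$. So $x_I$ kills the
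other simple modules, and acts on $V_I$ as a non-zero multiple of the projection
onto $kv_\emptyset$. Simple $A$-modules are gradable, and the $v_K$ are
homogeneous because $T$ lies in degree $0$. Hence $x_{I,0}$ acts on the simple
modules as $x_I$ does. This proves the first assertion, and also that
$\varepsilon_IV_I=kv_\emptyset$.

The two expressions in the statement are additive under products, so it suffices
to treat a degree $d$ occurring in $\varepsilon_{I'}(J(A)/J(A)^2)\varepsilon_I$.
Then there is a non-split graded extension of $V_I$ by $V_{I'}$ in which their
vectors $v_\emptyset$ have degrees $0$ and $d$ respectively. It remains
non-split over $kQ$. Computing $\Ext^1_{kQ}(V_I,V_{I'})$ from \eqref{simple} by
the K\"unneth formula, we find that
\[
d=1_{\{j\}}-1_K\qquad\text{with}\quad j\notin I\cup I'\quad\text{and}\quad
I'\setminus I\subseteq K\subseteq I'.
\]
The class of the extension is $T$-invariant, so $d+1_{I'-1}-1_{I-1}=L\kappa$
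with $\kappa\in\ZZ^n$. Set $\nu:=\kappa+\frac12(1_{I-1}-1_{I'-1})$. By \eqref{L},
\[
L\nu=1_{\{j\}}-\rho,\qquad\text{where }\ \rho:=1_K+\tfrac12(1_I-1_{I'}),\quad
0\le\rho\le\one,\quad\rho_j=0 .
\]
It follows that $\nu\ne0$ and $\nu>-\one$. If $i\notin I\cup I'$, then
$\nu_{i-1}$ is an integer and hence non-negative. If $i\in I\cup I'$, then
$\nu_{i-1}=2\nu_i+\rho_i$. Going backwards from $j$ around $\ZZ/n$, we obtain
$\nu\ge0$. Thus $\kappa\ge-\frac12\one$, and so $\kappa\ge0$. Also
$|\nu|\ge\frac12$, since $2\nu$ is integral. These are the two assertions.
\end{proof}

We now define the complex. Form the external direct sum
$\mathcal J:=\bigoplus_{I,I'}\varepsilon_{I'}J(A)\varepsilon_I$. It is the
radical of a basic algebra of $A$, with complement $A_s:=\prod_Ik\varepsilon_I$.
The normalized bar resolutions of $\Lambda$ and of this basic algebra give a
projective bimodule resolution $F\to M$. It is the total complex of
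\[
F_{r,s}:=\Lambda\otimes_{kT}
\underbrace{J(\Lambda)^{\otimes r}\otimes_{kT}
\Bigl(\bigoplus_IA\varepsilon_I\Bigr)\otimes_{A_s}\mathcal J^{\otimes s}}
_{\text{inner factors}}
\otimes_{A_s}\Bigl(\bigoplus_I\varepsilon_IA\Bigr).
\]
The tensor powers are over $kT$ and $A_s$ respectively, and the differential is
the sum of the maps multiplying two adjacent factors. Decompose
\[
F=\bigoplus_{I,\ g\in\QQ^n}\Lambda\otimes_{kT}W_{I,g}\otimes_k\varepsilon_IA,
\]
where $g$ is the sum of the degrees of the inner factors. For a real number
$h\ge q$, let $Y$ be the sum of the terms with
\begin{equation}\label{cut}
g-1_{I-1}\notin\Sigma\qquad\text{and}\qquad |g|-\tfrac12|I|\le h .
\end{equation}

\begin{Proposition}\label{tilting}
The space $Y$ is a finite-dimensional subcomplex of $F$, and the cone $X$ of
$Y\to M$ is a two-sided tilting complex between $\Lambda$ and $A$.
\end{Proposition}

\begin{proof}
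Multiplying two inner factors does not change $(I,g)$. The leftmost
multiplication subtracts an element of $\NN^n$ from $g$. The rightmost one
replaces $(I,g)$ by $(I',g-d)$, with $d$ as in Lemma~\ref{positive}. Since
$\Sigma$ is closed under addition, all of them preserve \eqref{cut}. Moreover
each inner factor from $J(\Lambda)$ or $\mathcal J$ contributes at least
$\frac12$ to $|g|-\frac12|I|$. So $r+s$ is bounded on $Y$, and the first
assertion holds.

Next we claim that $X\otimes_AV_I\cong X_I$ in $D^b(\Lambda)$. Fix $I$ and let
$\mathcal R$ be the set of all $g$ satisfying \eqref{cut}. It is closed under
subtracting elements of $\NN^n$. For a graded projective $\Lambda$-module $E$,
let $E_{\mathcal R}$ be the submodule generated by the components with degree in
$\mathcal R$. This is an additive subfunctor of the identity. In any
decomposition of $E$ into graded indecomposables, it selects the summands
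generated in a degree belonging to $\mathcal R$. In particular
$Y\otimes_AV_I=(F\otimes_AV_I)_{\mathcal R}$.

Put $v_\emptyset\in V_I$ in degree $0$. Then $F\otimes_AV_I$ is a graded
projective resolution of the $\Lambda$-module $V_I$. So it is homotopy
equivalent, as a graded complex, to $\mathsf K(R_I)$ with $(y^a)^*$ in degree
$a$. Hence
\[
X\otimes_AV_I\cong\mathsf K(R_I)/\mathsf K(R_I)_{\mathcal R}.
\]
Since $h\ge q$, a monomial $y^a\in R_I$ has $a\in\mathcal R$ exactly when
$y^a\notin\mathfrak a_I$. So the right-hand side is $X_I$, as claimed.

By Proposition~\ref{simpleminded} and {\sf(K3)}, there is a two-sided tilting
complex $X'$ between a symmetric algebra $A'$ and $\Lambda$ such that
$X'\otimes_\Lambda X$ sends simple modules to simple modules. Then
$X'\otimes_\Lambda X$ has homology in degree $0$ only. This homology bimodule
has finite projective dimension on each side, so it is projective on each side.
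It induces a stable equivalence of Morita type, because $X$ is stably isomorphic
to $M$ and $X'$ induces such an equivalence \cite{Ric91}. By {\sf(K2)} it
induces a Morita equivalence. Hence $X$ is two-sided tilting.
\end{proof}

\begin{Proposition}\label{SL2}
For the grading of Lemma~\ref{grading} and $h=q$, the complex $X$ is admissible
for $S=\SL_2(2^n)$.
\end{Proposition}

\begin{proof}
The group $\Phi$ permutes the $x_I$, the $x_{I,0}$ and the $\varepsilon_I$
according to its action on the sets $I$, and it preserves \eqref{cut}. Letting
it act on all tensor factors makes $X$ a complex of modules for
$\Gamma_S=(S\times H)\rtimes\Delta\Phi$.

The $k\Phi$-modules $\Lambda=kT\oplus J(\Lambda)$, $\bigoplus_IA\varepsilon_I$
and $A_s\oplus\mathcal J$ are direct summands of permutation modules. A tensor
product over $kT$ or $A_s$ is a $\Phi$-stable direct summand of the tensor
product over $k$. So the sum $W$ of the $W_{I,g}$ satisfying \eqref{cut} is a
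$2$-permutation $k\Phi$-module. The terms of $Y$ are direct summands of
$kH\otimes W\otimes kS=\Ind_{\Delta\Phi}^{\Gamma_S}W$, and $M$ is a direct
summand of $kS=\Ind_{\Delta\widetilde H}^{\Gamma_S}k$. This proves {\sf(A1)}.
Condition {\sf(A3)} holds because $C_{\widetilde H}(Q)=Q$.

For {\sf(A2)} we may assume that $U\le Q\rtimes\Phi$. If $U\cap Q\ne1$, then
$Y(\Delta U)=0$ and $C_S(U)=C_Q(U)=C_H(U)$. So $X(\Delta U)$ is the regular
bimodule $kC_Q(U)$. If $U\cap Q=1$, then we may assume that $U\le\Phi$, by the
additive form of Hilbert's Theorem~90. Write $|U|=2^\ell$ and $m:=n/2^\ell$.
Then $C_S(U)=\SL_2(2^m)$, and $C_H(U)$ is its Borel subgroup. The Brauer
quotients of our graded spaces are graded by $(\QQ^n)^U$.

\smallskip\noindent
$\bullet$ \textsl{Suppose that $m=1$.} Then $\Lambda(U)\cong kC_2$ lies in
degrees $0$ and $\one$, and it maps isomorphically onto
$A(U)=B_0(k\mathfrak S_3)$. The only $U$-stable set $I$ is $\emptyset$. So all
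inner factors of $F(\Delta U)$ have degrees in $\NN\one\subseteq\Sigma$. Hence
$Y(\Delta U)=0$, and $X(\Delta U)=A(U)$ induces a Morita equivalence.

\smallskip\noindent
$\bullet$ \textsl{Suppose that $m\ge2$.} We mark the objects attached to
$\SL_2(2^m)$ with a bar. The $U$-orbit $O$ of $i\in\ZZ/n$ is its residue class
modulo $m$. The element $t^O$ is a non-zero multiple of
$\sum_{x\neq0}x^{-\lambda}u(x)$, where
$\lambda=\sum_{j\in O}2^j\equiv2^{i+\ell}\pmod{2^m-1}$. Hence
$\Br_U(t^O)\in k^\times\,\overline t_{i+\ell}$. Identify $(\QQ^n)^U$ with
$\QQ^m$ by $1_O\mapsto1_{\{i+\ell\}}$. Then the induced grading of
$k\SL_2(2^m)$ is compatible, and we use it to define the barred objects. The
identification commutes with cyclic shifts. So it takes $L$ and $\Sigma$ to
$\overline L$ and $\overline\Sigma$, and it divides $|\cdot|$ by $2^\ell$. It
also gives a bijection $I\mapsto\overline I$ from the $U$-stable proper subsets
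of $\ZZ/n$ to the proper subsets of $\ZZ/m$.

As $|T|$ is odd, restriction $\lambda\mapsto\overline\lambda$ is a bijection
from the $U$-fixed weights to $\Irr(\overline T)$, and
$\Br_U(e_\lambda)=e_{\overline\lambda}$. For $U$-stable $I$ we thus get
$\Br_U(x_I)\in k^\times\,\overline x_{\overline I}$. The map $\Br_U$ commutes
with taking components of degree $0$ and Fitting idempotents, so
$\Br_U(\varepsilon_I)=\overline\varepsilon_{\overline I}$. Since $\Br_U$
preserves nilpotent elements, the decompositions $kT\oplus J(\Lambda)$ and
$A_s\oplus\mathcal J$ give $J(\Lambda)(U)=J(\overline\Lambda)$ and
$\mathcal J(U)=\overline{\mathcal J}$.

Now $F_{r,s}$ is a direct sum, over sequences of weights and subsets, of tensor
products over $k$. Only the $U$-fixed sequences contribute to its Brauer
quotient, and for these the Brauer construction can be applied factor by factor.
Hence $F(\Delta U)\cong\overline F$, compatibly with differentials,
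augmentations and degrees. Condition \eqref{cut} becomes the same condition for
$\SL_2(2^m)$, with the bound $\overline h=2^n/2^\ell\ge2^m$. Therefore
$X(\Delta U)\cong\overline X$, which is two-sided tilting by
Proposition~\ref{tilting}.
\end{proof}

\section{Proof of Theorem \ref{Main}(b)}\label{sec:b}

We begin by relating condition {\sf(A2)} to Rickard complexes for overgroups.
Induction from a diagonal subgroup, as used here, comes from \cite{Mar96}.

\begin{Lemma}\label{induce}
Let $S\trianglelefteq G$ be a direct product of simple groups from
Theorem~\ref{Walter}, with principal block idempotent $e$ and Sylow $2$-subgroup
$Q$. Set $H:=N_S(Q)$, $G':=N_G(Q)$ and $\Gamma:=(S\times H)\Delta G'$. Let
$C=eC$ be a bounded complex of relatively $\Delta G'$-projective $2$-permutation
$k\Gamma$-modules, and set $\widehat C:=\Ind_\Gamma^{G\times G'}C$.
\begin{enumerate}
\item[\rm(a)] For every $2$-subgroup $U\le G'$, the complex
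$\widehat C(\Delta U)$ is induced from the complex $C(\Delta U)$ of modules for
$(C_S(U)\times C_H(U))\Delta C_{G'}(U)$.
\item[\rm(b)] The complex $\widehat C$ is a Rickard complex between $kGe$ and
$kG'$ if and only if, for every $2$-subgroup $U\le G'$, the complex
$C(\Delta U)$ is two-sided tilting between $B_0(kC_S(U))$ and $B_0(kC_H(U))$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) By the Frattini argument $G=SG'$, so
$\widehat C=C\otimes_{kH}kG'=\bigoplus_{x\in H\backslash G'}C\otimes x$. If
$\Delta U$ stabilizes $C\otimes x$, then $(u,u)$ acts on it as $(u,xux^{-1})$
acts on $C$. Suppose that this summand has a non-zero Brauer quotient. Then
$\{(u,xux^{-1})\mid u\in U\}$ is conjugate under $S\times H$ to a subgroup of
$\Delta G'$. So there are $s\in S$ and $y\in H$ with $sus^{-1}=yxu(yx)^{-1}$ for
all $u\in U$. In particular $U$ normalizes $s^{-1}Qs$.
Lemma~\ref{fusion}(b) gives $s\in HC_S(U)$, and hence $x\in HC_{G'}(U)$. Thus
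\[
\widehat C(\Delta U)=C(\Delta U)\otimes_{kC_H(U)}kC_{G'}(U).
\]
Lemma~\ref{fusion}(b) also gives $C_G(U)=C_S(U)C_{G'}(U)$, and (a) follows.

(b) By (a) we also have
$\widehat C(\Delta U)=kC_G(U)\otimes_{kC_S(U)}C(\Delta U)$. So the adjunction
maps of $\widehat C(\Delta U)$ are obtained from those of $C(\Delta U)$ by
applying the faithful exact functors $kC_G(U)\otimes_{kC_S(U)}-$ and
$kC_{G'}(U)\otimes_{kC_H(U)}-$. Therefore one of these complexes is two-sided
tilting if and only if the other is. We conclude by Lemma~\ref{fusion}(a) and
{\sf(K1)}.
\end{proof}

Type (1) of Theorem~\ref{Walter} is covered by Proposition~\ref{SL2}. For the
other two types we start from known equivalences.

\begin{Proposition}\label{others}
Every simple group $S$ of type {\rm(2)} or {\rm(3)} has an admissible complex.
\end{Proposition}

\begin{proof}
Write $\widetilde H=G'\times\Phi$, where $G'=\mathfrak S_4$ in type (2) and
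$G'=H$ in type (3), and set $\Gamma:=(S\times H)\Delta G'$. All $2$-subgroups of
$\widetilde H$ lie in $G'$. We first find a complex $C$ of relatively
$\Delta G'$-projective $2$-permutation $k\Gamma$-modules satisfying {\sf(A2)}.

In type (3), the principal blocks of $S$ and $H$ are splendidly Rickard
equivalent, by the known case of abelian Sylow $2$-subgroups
\cite[Theorem~4.36]{CR13}. Let $C$ be such a Rickard complex. It satisfies
{\sf(A2)} by {\sf(K1)}.

In type (2), set $G:=\PGL_2(q)$ and let $q_1\in\{3,5\}$ be congruent to $q$
modulo $8$. Set $G_1:=\PGL_2(q_1)$ and $S_1:=\PSL_2(q_1)$. Identify $G'$ with
the normalizer in $G_1$ of a Sylow $2$-subgroup of $S_1$, and let $P$ be a Sylow
$2$-subgroup of $G'$. By Lemma~\ref{fusion}(a), $G$ and $G_1$ have the same
fusion system on the dihedral group $P$. By \cite[Theorem~1.1(5),(6)]{KL20}, the
module $\Sc(G\times G_1,\Delta P)$ induces a Morita equivalence between
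$B_0(kG)$ and $B_0(kG_1)$. By Green's indecomposability theorem, it is induced
from $M_1:=\Sc((S\times S_1)\Delta P,\Delta P)$.

If $q_1=3$, then $G_1=G'$ and we take $C:=M_1$. If $q_1=5$, then
$S_1\cong\SL_2(4)$ and $G_1=\Aut(S_1)$. We take $C:=M_1\otimes_{kS_1}C_1$, where
$C_1$ is given by Proposition~\ref{SL2} and $\Delta P$ acts diagonally. By the
Mackey formula, the terms of $C$ are $2$-permutation modules with vertices of
the form $\{(gug^{-1},u)\mid u\in U\}$, where $g\in S_1$ and
$U\le P\cap g^{-1}Pg$. Lemma~\ref{fusion}(b) gives $g\in HC_{S_1}(U)$, so such a
vertex is conjugate in $\Gamma$ to $\Delta U$. In both cases
$\Ind_\Gamma^{G\times G'}C$ is a Rickard complex; for $q_1=5$ this follows from
Lemma~\ref{induce}(b) applied to $C_1$. So $C$ satisfies {\sf(A2)}, again by
Lemma~\ref{induce}(b).

Finally, $\Gamma_S=\Gamma\rtimes\Delta\Phi$, where $\Delta\Phi$ has odd order
and centralizes a Sylow $2$-subgroup of $\Gamma$. The terms of $C$ lie in
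$B_0(k\Gamma)$, which is the only block covering $B_0(k[S\times H])$. By
{\sf(K4)}, $C$ extends to a complex of $B_0(k\Gamma_S)$-modules, and this
extension satisfies {\sf(A1)} and {\sf(A2)}. Its Brauer quotient at $\Delta Q$
lies in the principal block of $C_{\Gamma_S}(\Delta Q)=Q\times Q\times\Delta\Phi$,
so $\Delta\Phi$ acts trivially on it. As $C_{\widetilde H}(Q)=Q\times\Phi$, this
is {\sf(A3)}.
\end{proof}

It remains to treat direct products. Ordinary tensor powers of complexes are not
suitable, since their Brauer quotients at a permutation of the factors lose the
differential. We use the simplicial tensor powers of Dold and Puppe \cite{DP61}
instead.

\begin{Proposition}\label{products}
Let $S=S_1\times\dots\times S_r$ be a product of simple groups from
Theorem~\ref{Walter}. Then $S$ has an admissible complex.
\end{Proposition}

\begin{proof}
Identify isomorphic factors. Choose Sylow $2$-subgroups $Q_i$ and admissible
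complexes $C_i$ which depend only on the isomorphism type of $S_i$, and shift
the $C_i$ into non-negative homological degrees. The groups $\widetilde H$ and
$\Gamma_S$ are the split extensions of $\prod_i\widetilde H_i$ and
$\prod_i\Gamma_{S_i}$ by the group of permutations of isomorphic factors.

Let $K_i$ be the simplicial $k\Gamma_{S_i}$-module associated with $C_i$ by the
Dold--Kan correspondence. Its terms are finite direct sums of terms of $C_i$.
The degreewise tensor product $K:=K_1\otimes\dots\otimes K_r$ is a simplicial
$k\Gamma_S$-module. Let $C$ be its normalized chain complex. It is bounded, and
its terms are direct summands of terms of $K$.

Each term of $K_i$ is a direct summand of the permutation module on a set which
maps equivariantly to $\Gamma_{S_i}/\Delta\widetilde H_i$. So each term of $K$
is a direct summand of the permutation module on a set which maps equivariantly
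to $\prod_i\Gamma_{S_i}/\Delta\widetilde H_i=\Gamma_S/\Delta\widetilde H$. This
proves {\sf(A1)}. Condition {\sf(A3)} holds because
$C_{\widetilde H}(Q)=\prod_iC_{\widetilde H_i}(Q_i)$ and
$K(\Delta Q)=\bigotimes_iK_i(\Delta Q_i)$.

Let $U\le\widetilde H$ be a $2$-subgroup, and let $i$ run over representatives
of its orbits on the factors. Let $d_i$ be the length of the orbit of $i$, and
let $U_i\le\widetilde H_i$ be the image of the stabilizer of $i$. Then
$C_S(U)\cong\prod_iC_{S_i}(U_i)$, and similarly for $H$. Sending a
$\Delta U_i$-fixed vector to the tensor product of its $d_i$ translates is
additive modulo relative traces from proper subgroups, and raises scalars to the
power $d_i$. We obtain a natural map
\[
\bigotimes_iK_i(\Delta U_i)^{[d_i]}\longrightarrow K(\Delta U),
\]
where $[d_i]$ denotes the twist by the automorphism $x\mapsto x^{d_i}$ of $k$.
For permutation modules, this map is a bijection between the bases of fixed
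points. By naturality it is an isomorphism for their direct summands, and it
respects the simplicial structure and the action of $C_S(U)\times C_H(U)$. By
the Eilenberg--Zilber theorem, $C(\Delta U)$ is therefore homotopy equivalent to
$\bigotimes_iC_i(\Delta U_i)^{[d_i]}$. Twisting by automorphisms of $k$ and
forming outer tensor products preserve principal blocks and two-sided tilting
complexes. This proves {\sf(A2)}.
\end{proof}

\section{Proof of Theorem \ref{Main}}

\begin{proof}[\bf Proof of Theorem~\ref{Main}]
Part (b) follows from Theorem~\ref{Walter} and Proposition~\ref{products}. We
deduce (a). Set $G':=N_G(Q)$.

First we reduce to the case $O_{2'}(N)=1$. Set $O:=O_{2'}(N)$. The group $O$
acts trivially on $kGb$, so $G'\cap O=C_O(Q)$ acts trivially on $kG'\Br_Q(b)$.
The normalizer of $QO/O$ in $G/O$ is $G'/C_O(Q)$, and $\Br_Q$ commutes with the
quotient maps. Thus both algebras map isomorphically onto the corresponding
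algebras for $G/O$. Since the kernels have odd order, the inflation of a
splendid Rickard complex is a splendid Rickard complex. So we may assume that
$O=1$.

By Theorem~\ref{Walter}, $O^{2'}(N)=Q_0\times S$, where $Q_0$ is an abelian
$2$-group and $S$ is a direct product of simple groups. Both factors are normal
in $G$. We have $Q=Q_0\times Q_1$ with $Q_1:=Q\cap S$, and $G'=N_G(Q_1)$. Let
$e$ be the principal block idempotent of $kS$, so that $be=b$, and set
$H:=N_S(Q_1)$.

Conjugation on $S$ defines a homomorphism from $\Gamma:=(S\times H)\Delta G'$ to
$\Gamma_S$. Since $Z(S)=1$, the preimage of $\Delta\widetilde H$ is $\Delta G'$,
and $\Gamma/\Delta G'=\Gamma_S/\Delta\widetilde H$ as $\Gamma$-sets. Let $C$ be
the pull-back to $\Gamma$ of an admissible complex for $S$. By {\sf(A1)},
{\sf(A2)} and Lemma~\ref{induce}(b), the induced complex $\widehat C$ is a
Rickard complex between $kGe$ and $kG'$. So there is a block idempotent $c'$ of
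$kG'$ such that $b\widehat Cc'$ is a Rickard complex between $kGb$ and $kG'c'$,
while $b\widehat C(1-c')$ and $(e-b)\widehat Cc'$ are contractible.

\smallskip\noindent\textbf{Claim 1.} We have $c'=c$.

The complex $C(\Delta Q_1)$ is two-sided tilting over the local algebra $kQ_1$.
So its homology lies in one degree and is free of rank one on each side. By
{\sf(A3)}, $\Delta C_G(Q_1)$ acts trivially on it. Lemma~\ref{induce}(a) now
shows that the homology of $\widehat C(\Delta Q_1)$ is the regular bimodule
$kC_G(Q_1)$. Applying the Brauer construction to the two contractible complexes,
and using $\Br_{Q_1}(e)=1$, we get $\Br_{Q_1}(b)=\Br_{Q_1}(c')$. Hence
$c=\Br_Q(b)=\Br_Q(c')$, and this equals $c'$ because $Q$ is normal in $G'$.

\smallskip\noindent\textbf{Claim 2.} The Rickard complex $b\widehat Cc$ is
splendid.

Let $D$ be a defect group of $c$. By the Harris--Kn\"orr theorem \cite{HK85} it
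is also a defect group of $b$. An indecomposable summand of a term of
$b\widehat Cc$ is a $2$-permutation module with a vertex $\Delta U$, where
$U\le G'$. Its Brauer quotient at $\Delta U$ is non-zero, so $\Br_U(c)\ne0$.
Therefore $U$ is conjugate in $G'$ to a subgroup of $D$, and the summand is
relatively $\Delta D$-projective. This completes the proof.
\end{proof}

\begin{thebibliography}{AKO11}

\bibitem[Alp76]{Alp76}
{\sc J.L.~Alperin}, \emph{Isomorphic blocks},
J.~Algebra \textbf{43} (1976), 694--698.

\bibitem[AKO11]{AKO11}
{\sc M.~Aschbacher, R.~Kessar, B.~Oliver},
\emph{Fusion Systems in Algebra and Topology},
London Math.~Soc.~Lecture Note Series \textbf{391}, Cambridge Univ.~Press, 2011.

\bibitem[BGS96]{BGS96}
{\sc A.~Beilinson, V.~Ginzburg, W.~Soergel},
\emph{Koszul duality patterns in representation theory},
J.~Amer.~Math.~Soc. \textbf{9} (1996), 473--527.

\bibitem[Bom80]{Bom80}
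{\sc E.~Bombieri}, \emph{Thompson's problem $(\sigma^2=3)$},
Invent.~Math. \textbf{58} (1980), 77--100.

\bibitem[Bou98]{Bou98}
{\sc S.~Bouc}, \emph{R\'esolutions de foncteurs de Mackey},
Proc.~Sympos.~Pure Math. \textbf{63} (1998), 31--83.

\bibitem[BKR01]{BKR01}
{\sc T.~Bridgeland, A.~King, M.~Reid},
\emph{The McKay correspondence as an equivalence of derived categories},
J.~Amer.~Math.~Soc. \textbf{14} (2001), 535--554.

\bibitem[CR13]{CR13}
{\sc D.A.~Craven, R.~Rouquier},
\emph{Perverse equivalences and Brou\'e's conjecture},
Adv.~Math. \textbf{248} (2013), 1--58.

\bibitem[Dad77]{Dad77}
{\sc E.C.~Dade}, \emph{Remarks on isomorphic blocks},
J.~Algebra \textbf{45} (1977), 254--258.

\bibitem[DHZ06]{DHZ06}
{\sc D.I.~Dais, M.~Henk, G.M.~Ziegler},
\emph{On the existence of crepant resolutions of Gorenstein abelian quotient
singularities in dimensions $\ge4$},
Contemp.~Math. \textbf{423} (2006), 125--193.

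\bibitem[DP61]{DP61}
{\sc A.~Dold, D.~Puppe},
\emph{Homologie nicht-additiver Funktoren. Anwendungen},
Ann.~Inst.~Fourier \textbf{11} (1961), 201--312.

\bibitem[HK85]{HK85}
{\sc M.E.~Harris, R.~Kn\"orr},
\emph{Brauer correspondence for covering blocks of finite groups},
Comm.~Algebra \textbf{13} (1985), 1213--1218.

\bibitem[HW12]{HW12}
{\sc H.~Horimoto, A.~Watanabe},
\emph{On a perfect isometry between principal $p$-blocks of finite groups with
cyclic $p$-hyperfocal subgroups},
RIMS K\^oky\^uroku \textbf{1811} (2012), 123--129.

\bibitem[HZ17]{HZ17}
{\sc X.~Hu, Y.~Zhou},
\emph{Blocks with the hyperfocal subgroup $\ZZ_{2^n}\times\ZZ_{2^n}$},
arXiv:1709.05983.

\bibitem[HZZ26]{HZZ26}
{\sc X.~Hu, K.~Zhang, Y.~Zhou},
\emph{Hyperfocal subalgebras of hyperfocal abelian Frobenius blocks},
arXiv:2602.20613.

\bibitem[KL20]{KL20}
{\sc S.~Koshitani, C.~Lassueur},
\emph{Splendid Morita equivalences for principal $2$-blocks with dihedral defect
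groups}, Math.~Z. \textbf{294} (2020), 639--666.

\bibitem[KLS22]{KLS22}
{\sc S.~Koshitani, C.~Lassueur, B.~Sambale},
\emph{Splendid Morita equivalences for principal blocks with semidihedral defect
groups}, Proc.~Amer.~Math.~Soc. \textbf{150} (2022), 41--53.

\bibitem[Lin96]{Lin96}
{\sc M.~Linckelmann},
\emph{Stable equivalences of Morita type for self-injective algebras and
$p$-groups}, Math.~Z. \textbf{223} (1996), 87--100.

\bibitem[Mar96]{Mar96}
{\sc A.~Marcus},
\emph{On equivalences between blocks of group algebras: reduction to the simple
components}, J.~Algebra \textbf{184} (1996), 372--396.

\bibitem[Oku00]{Oku00}
{\sc T.~Okuyama}, \emph{Derived equivalence in $\SL(2,q)$}, preprint, 2000.

\bibitem[Pui00]{Pui00}
{\sc L.~Puig}, \emph{The hyperfocal subalgebra of a block},
Invent.~Math. \textbf{141} (2000), 365--397.

\bibitem[Ric91]{Ric91}
{\sc J.~Rickard}, \emph{Derived equivalences as derived functors},
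J.~London Math.~Soc. \textbf{43} (1991), 37--48.

\bibitem[Ric96]{Ric96}
{\sc J.~Rickard},
\emph{Splendid equivalences: derived categories and permutation modules},
Proc.~London Math.~Soc. \textbf{72} (1996), 331--358.

\bibitem[Ric02]{Ric02}
{\sc J.~Rickard},
\emph{Equivalences of derived categories for symmetric algebras},
J.~Algebra \textbf{257} (2002), 460--481.

\bibitem[Rou01]{Rou01}
{\sc R.~Rouquier}, \emph{Block theory via stable and Rickard equivalences},
in: Modular Representation Theory of Finite Groups (Charlottesville, 1998),
de Gruyter, Berlin, 2001, 101--146.

\bibitem[Rou11]{Rou11}
{\sc R.~Rouquier},
\emph{Automorphismes, graduations et cat\'egories triangul\'ees},
J.~Inst.~Math.~Jussieu \textbf{10} (2011), 713--751.

\bibitem[Wal69]{Wal69}
{\sc J.H.~Walter},
\emph{The characterization of finite groups with abelian Sylow $2$-subgroups},
Ann.~of Math. \textbf{89} (1969), 405--514.

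\bibitem[Wat14]{Wat14}
{\sc A.~Watanabe},
\emph{The number of irreducible Brauer characters in a $p$-block of a finite
group with cyclic hyperfocal subgroup},
J.~Algebra \textbf{416} (2014), 167--183.

\end{thebibliography}
\end{document}
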